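\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\renewcommand{\mathcal}{\mathscr}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand\pr{\noindent\textit{Proof} : }
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\renewcommand\P{\mathbb{P}}
\newcommand\G{\mathbb{G}}
\newcommand\A{\mathbb{A}}
\renewcommand\O{\mathcal{O}}

\begin{document}
\title{Vector bundles on Fano threefolds and intermediate Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The intermediate Jacobian of a cubic threefold is birational to a moduli space of vector bundles. We show that nothing similar happens for the other non-rational Fano threefolds. More precisely, a very general Fano threefold $X$ carries a family of vector bundles, or of $1$-cycles, whose Abel--Jacobi map is dominant with rationally connected fibers if and only if $X$ is rational or birational to a cubic threefold. In the 13 remaining families, which include the quartic threefold, the integral Hodge conjecture fails for the product of $X$ with a curve.
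\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a smooth complex Fano threefold, with intermediate Jacobian $JX$. A family of $1$-cycles on $X$, parametrized by a variety $B$, has an Abel--Jacobi map $B\rightarrow JX$; so has a family of vector bundles, through the second Chern class. For the moduli space of rank 2 Ulrich bundles on a cubic threefold, this map is birational \cite{MT,IM,Dr}. This gives the cubic a special place among the examples of \cite{B3}. When it varies among the cubics containing a fixed K3 surface, the Lagrangian subvarieties provided by Tyurin's construction are birational to abelian varieties, and they are the fibers of a rational Lagrangian fibration of $\mathrm{OG}_{10}$.

Which Fano threefolds have a moduli space birational to $JX$, or at least fibered over $JX$ with rationally connected fibers? Many such fibrations are known on the intersection of two quadrics \cite{C} and on the cubic \cite{HRS,V2,LLPZ}, and Voisin asked in \cite{V2} whether a rationally connected threefold always has one. She later found a counterexample, the desingularization of a very general quartic double solid with 7 nodes \cite{V3}. Her proof uses that the intermediate Jacobian has dimension 3, so that its minimal class is algebraic. As far as I know the question has remained open for all the non-rational Fano threefolds which are not birational to a cubic. We settle it for the very general member of every family.

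\begin{thm*}
Let $X$ be a very general member of one of the $105$ families of Fano threefolds. The following conditions are equivalent:

$\mathrm{(i)}$ Some family of vector bundles on $X$ has a dominant Abel--Jacobi map with rationally connected general fiber.

$\mathrm{(ii)}$ Some family of $1$-cycles on $X$ has this property.

$\mathrm{(iii)}$ For every smooth projective curve $C$, the Hodge classes in $H^4(C\times X,\Z)$ are algebraic.

$\mathrm{(iv)}$ $X$ is rational, or birational to a smooth cubic threefold.

\noindent If they do not hold, there exist a curve $C$ and a Hodge class in $H^4(C\times X,\Z)$ no odd multiple of which is algebraic.
\end{thm*}

The conditions fail for 13 families, listed in \S 4. Among them are the quartic threefold, the quartic double solid, and the complete intersections of type $(2,3)$ and $(2,2,2)$ studied in \cite{B3}.

\begin{cor*}
Let $X$ be a very general member of one of these $13$ families. Let $\mathcal{M}$ be an irreducible subvariety of a moduli space of simple vector bundles on $X$, or of a Hilbert scheme of curves in $X$. If the Abel--Jacobi map $\mathcal{M}\dasharrow JX$ is dominant, its general fiber is not rationally connected. If moreover it is generically finite, its degree is even.
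\end{cor*}

Like the proofs of stable irrationality in \cite{V3,CP,B2,HT}, ours starts from the Artin--Mumford threefold $Y$, which has a 2-torsion class in $H^3(Y,\Z)$. By an argument going back to Gabber, this class produces a non-algebraic \emph{torsion} class on $C\times Y$ for some curve $C$ (\S 2). The torsion disappears when we pass from $Y$ to a smooth Fano threefold. The main point (\S 3) is that it can be recovered from the toric part of the limit intermediate Jacobian. This allows us to represent our class by a rational map from $C$ to that limit. We then deform the curve and the map together with the threefold, and obtain a non-algebraic Hodge class of infinite order. Since the result can be iterated, elementary degenerations suffice to reach the 13 families (\S\S 4--6).

\section{Hodge classes on $C\times X$}

We work over $\C$. In \S\S 1--3, a \emph{threefold} is a smooth projective rationally connected variety of dimension 3. A variety which is singular or not complete is called rationally connected if it is irreducible and has a rationally connected smooth projective model. We will be interested in classes up to odd multiples; so for any variety $W$, we write $H^3(W)$ and $H^3_c(W)$ for the integral cohomology groups \emph{modulo their odd torsion}. Homology has integral coefficients.

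Let $B$ and $W$ be smooth varieties, not necessarily complete, and let $Z$ be a cycle of codimension 2 on $B\times W$. The slant product with the class of $Z$ is a homomorphism
\[Z_*:H_1(B)\rightarrow H^3(W)\,,\]
compatible with restriction to open subsets of $B$ and of $W$. For a threefold $X$, the intermediate Jacobian $JX$ is an abelian variety, and $H_1(JX)$ is $H^3(X)$ modulo torsion. If $W=X$ and $B$ is connected, the Abel--Jacobi map $\Phi_Z:B\rightarrow JX$, which is defined up to translation, induces $Z_*$ modulo torsion.

Let $C$ be a smooth projective curve. We have
\[H^4(C\times X,\Z)=H^4(X,\Z)\oplus \operatorname{Hom}(H_1(C),H^3(X,\Z))\oplus H^2(X,\Z)\,.\]
The first summand is algebraic by \cite{V1}, and the last one by the Lefschetz theorem. An element $c$ of the middle summand is a Hodge class if and only if it is induced, modulo torsion, by a morphism $C\rightarrow JX$. It is algebraic if and only if $c=Z_*$ for some cycle $Z$.

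We will say that $X$ is \emph{obstructed} if there exist a curve $C$ and a Hodge class $c:H_1(C)\rightarrow H^3(X)$ such that no odd multiple of $c$ is of the form $Z_*$. The link with our problem is the following observation, which comes from \cite{V2}.

\begin{prop}\label{rc}
Assume that $H^3(X,\Z)$ is torsion free, that $\Phi_Z:B\rightarrow JX$ is dominant, and that its general fiber has $d$ irreducible components, all rationally connected. If $d$ is odd, $X$ is not obstructed. If $d=1$, the Hodge classes in $H^4(C\times X,\Z)$ are algebraic for every $C$.
\end{prop}

\pr We may assume that $B$ is projective. Let $B\rightarrow B'\rightarrow JX$ be the Stein factorization of $\Phi_Z$; the second map has degree $d$. Let $g:C\rightarrow JX$ be a morphism. Composing $g$ with a translation does not change $g_*$, so we may assume that $g(C)$ passes through a general point of $JX$. If $d$ is odd, some component of $C\times_{JX}B'$ has odd degree $m\leq d$ over $C$; let $p:C'\rightarrow C$ be its normalization. The general fiber of $B\times_{B'}C'\rightarrow C'$ is rationally connected, so by \cite{GHS} there is a map $s:C'\rightarrow B$ with $\Phi_Z\circ s=g\circ p$. The cycle $Z'=(p\times 1)_*(s\times 1)^*Z$ satisfies $Z'_*=g_*p_*p^*=mg_*$.\qed

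\medskip
By a theorem of Colliot-Th\'el\`ene and Voisin \cite[\S 3]{CV}, if $W$ is smooth projective and $CH_0(W)$ is supported on a surface, the group of integral Hodge classes of degree 4 modulo algebraic classes is finite, and its subgroup killed by 2 is isomorphic to the unramified cohomology group $H^3_{\mathrm{nr}}(W,\Z/2)$. Therefore
\begin{equation}\label{nr}
X \text{ is obstructed}\quad\Longleftrightarrow\quad H^3_{\mathrm{nr}}(C\times X,\Z/2)\neq 0\ \text{ for some curve } C\,.
\end{equation}

\begin{lem}\label{inv}
$1)$ A threefold stably birational to an obstructed threefold is obstructed.

$2)$ In a smooth projective family of threefolds over an irreducible variety $T$, either the very general fiber is obstructed, or the very general fiber is not obstructed.
\end{lem}

\pr The right-hand side of (\ref{nr}) is a stable birational invariant, hence 1). It is also invariant under conjugation by automorphisms of the field $\C$. The family in 2) is defined over a countable algebraically closed field $k$. The points of $T$ which lie on no proper subvariety defined over $k$ are conjugate under $\operatorname{Aut}(\C/k)$, and so are the corresponding fibers.\qed

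\section{Specializing cycles}

Let $T$ be a smooth connected curve and $0\in T$. Let $\mathcal{X}\rightarrow T$ be a flat projective morphism, whose fibers $X_t$ are threefolds for $t\neq 0$. Let $U$ be a smooth open subscheme of the scheme $X_0$. Then $\mathcal{U}:=\mathcal{X}\smallsetminus(X_0\smallsetminus U)$ is smooth over $T$.

Choose a compact deformation retract $K$ of $U$. If $\Delta$ is a small disk around $0$, the inclusion $K\subset U$ extends to a continuous map $K\times\Delta\rightarrow\mathcal{U}$ over $\Delta$. For $t$ in the punctured disk $\Delta^*$ this gives a restriction map
\[r:H^3(X_t)\rightarrow H^3(K)=H^3(U)\,.\]
If $\lambda=(\lambda_t)_{t\in\Delta^*}$ is a flat section of the local system of the $H^3(X_t)$, the class $r(\lambda_t)$ does not depend on $t$; we denote it by $r(\lambda)$.

\begin{lem}\label{spec}
Let $\mathcal{C}\rightarrow T$ be a smooth quasi-projective morphism of relative dimension $1$. For $i=1,\ldots,n$, let $(\gamma^i_t)_{t\in\Delta}$ be a continuous family of loops in its fibers $C_t$, and let $\lambda^i$ be a flat section as above. Suppose that for uncountably many $t\in\Delta^*$ there exist a cycle $Z_t$ on $C_t\times X_t$ and an odd integer $m_t$ such that $Z_{t*}\gamma^i_t=m_t\lambda^i_t$ for all $i$. Then there exist a cycle $Z$ on $C_0\times U$ and an odd integer $m$ such that $Z_*\gamma^i_0=m\,r(\lambda^i)$ for all $i$.
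\end{lem}

\pr Let $\bar{\mathcal{C}}\rightarrow T$ be a projective compactification of $\mathcal{C}$. The cycles on the fibers of $\bar{\mathcal{C}}\times_T\mathcal{X}$ are parametrized by countably many irreducible varieties, projective over $T$: take the components of fiber products of relative Hilbert schemes, together with a choice of multiplicities. One of them contains (the closure of) $Z_t$ for uncountably many $t$, hence dominates $T$. Take a curve in it which dominates $T$ and passes through one of these points. We get a finite covering $T'\rightarrow T$ by a smooth curve, a point $t'\in T'$ above some $t\in\Delta^*$, and a cycle $\mathcal{Z}$ on the smooth variety $\mathcal{C}\times_T\mathcal{U}\times_TT'$ whose restriction to the fiber at $t'$ is $Z_t$. Put $m=m_t$.

Let $\Delta'$ be the connected component of $t'$ in the preimage of $\Delta$. It is finite over $\Delta$, so it contains a point $0'$ above $0$. The slant product of $[\mathcal{Z}]$ with the family $\gamma^i$ is a class $\mu^i\in H^3(\mathcal{U}\times_T\Delta')$. Its restrictions to the fibers form a flat section over the preimage of $\Delta^*$ in $\Delta'$, which is connected. This section is equal to $m\lambda^i$ at $t'$, hence everywhere. Pulling back to $K\times\Delta'$, we see that the restriction of $\mu^i$ to the fiber at $0'$ is $m\,r(\lambda^i)$. So we can take for $Z$ the intersection of $\mathcal{Z}$ with the fiber at $0'$, in the Chow group of $C_0\times U$.\qed

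\medskip
As a first application we recover a result of Colliot-Th\'el\`ene \cite{CT}, based on an idea of Gabber; see also \cite{BO}.

\begin{prop}\label{tors}
If $H^3(X)$ contains an element $\tau$ of order $2$, the threefold $X$ is obstructed.
\end{prop}

\pr Take $\mathcal{X}=X\times T$ and $U=X$. Let $\mathcal{C}\rightarrow T$ be a family of smooth plane cubics degenerating to a nodal cubic, from which we remove the node; thus $C_0=\C^*$. Let $\gamma_0$ be the unit circle. For $t\neq 0$ the loop $\gamma_t$ is the vanishing cycle, which is part of a basis of $H_1(C_t)$. So there is a homomorphism $H_1(C_t)\rightarrow\Z\tau$ mapping $\gamma_t$ to $\tau$, and it is a Hodge class since it is torsion. If $X$ is not obstructed, Lemma \ref{spec} gives a cycle $Z$ on $\C^*\times X$ with $Z_*\gamma_0=\tau$. But $Z$ extends to $\P^1\times X$, so $Z_*\gamma_0=0$.\qed

\section{Deforming the obstruction}

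We keep the family $\mathcal{X}\rightarrow T$ of \S 2. We will say that a threefold $Y$ is a \emph{limit} of this family if there is a closed subset $D\subset Y$, which is a disjoint union of smooth rational curves and smooth rational surfaces, such that $U:=Y\smallsetminus D$ is isomorphic to an open subscheme of $X_0$. The basic example is the blow-up of $X_0$ at its singular points, when these are ordinary double points. But $X_0$ may also be reducible, or not normal.

\begin{prop}\label{main}
If a limit of the family is obstructed, so is the very general fiber $X_t$.
\end{prop}

\pr Suppose not. By Lemma \ref{inv}, $X_t$ is then unobstructed for all $t$ outside a countable set. By Proposition \ref{tors}, $H^3(X_t)$ is torsion free for $t\neq 0$. Let $Y$ be a limit, $C$ a smooth projective curve, and $c:H_1(C)\rightarrow H^3(Y)$ a Hodge class. We will prove that an odd multiple of $c$ is algebraic.

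\medskip
1) \emph{The limit intermediate Jacobian}. After a finite base change, which does not affect $X_0$, the monodromy on $H^3(X_t)$ is unipotent. Let $I\subset H^3(X_t)$ be the invariant sublattice, with the mixed Hodge structure induced by the limit mixed Hodge structure.

The $JX_t$ form an abelian scheme over $T\smallsetminus\{0\}$. Its connected N\'eron model $\mathcal{J}\rightarrow T$ is a smooth quasi-projective group scheme, whose fiber $J_0$ is a semi-abelian variety. Pushing loops from $J_0$ to a nearby fiber gives an isomorphism of mixed Hodge structures
\begin{equation}\label{neron}
H_1(J_0)\cong I(2)
\end{equation}
(see \cite{G} and \cite[\S 4]{Sa}). We will also use that $H_1$ is an equivalence from the category of semi-abelian varieties to that of torsion free, graded polarizable mixed Hodge structures of type $\{(-1,-1),(-1,0),(0,-1)\}$ \cite[10.1.3]{De}.

\medskip
2) \emph{The semi-abelian variety of $U$}. Since $H^3(D,\Z)$ and $H_3(D,\Z)$ vanish, the natural map $H^3_c(U)\rightarrow H^3(U)$ factors as a surjection followed by an injection:
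\[H^3_c(U)\twoheadrightarrow H^3(Y)\hookrightarrow H^3(U)\,.\]
We view $H^3(Y)$ as a subgroup of $H^3(U)$. The same map also factors as
\[H^3_c(U)\longrightarrow H^3(X_0)\xrightarrow{\ \operatorname{sp}\ } I\xrightarrow{\ r\ }H^3(U)\,,\]
where the specialization map $\operatorname{sp}$ is a morphism of mixed Hodge structures (apply \cite{St} to a semi-stable model dominating $\mathcal{X}$). Let $M$ be the quotient of $H^3_c(U)$ by its torsion. Since $I$ is torsion free, we get a morphism of mixed Hodge structures $e:M\rightarrow I$ such that
\[\pi:=r\circ e\quad\text{maps } M \text{ \emph{onto} } H^3(Y),\text{ torsion included.}\]

Let $F$ be the torsion subgroup of $H^3(Y)$, and $N:=\pi^{-1}(F)$. Then $\pi(N)=F$ and $M/N=H^3(Y)/F$. Moreover $N\otimes\mathbb{Q}$ is a quotient of $H^2(D,\mathbb{Q})$, so it is of type $(1,1)$. Therefore $M(2)=H_1(G)$ for a semi-abelian variety $G$, which is an extension
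\[0\rightarrow N\otimes\C^*\rightarrow G\rightarrow JY\rightarrow 0\,.\]
In view of (\ref{neron}), $e$ is induced by a homomorphism of algebraic groups $G\rightarrow J_0$.

\medskip
3) \emph{Representing $c$ by a map to $J_0$}. Modulo torsion, $c$ is induced by a morphism $C\rightarrow JY$. The fibration $G\rightarrow JY$ is locally trivial for the Zariski topology, so on a dense affine open subset $C^{\circ}$ of $C$ this morphism lifts to $g:C^{\circ}\rightarrow G$. We still write $c$ for the composite map $H_1(C^{\circ})\rightarrow H_1(C)\rightarrow H^3(Y)$. The difference $\varepsilon:=c-\pi\circ g_*$ takes its values in $F$.

Let $n$ be a positive integer which kills $F$. Since $H_1(C^{\circ})$ is free and $\pi(N)=F$, we can lift $\varepsilon$ to a homomorphism $\tilde\varepsilon:H_1(C^{\circ})\rightarrow N/nN$. By Kummer theory, every homomorphism $H_1(C^{\circ})\rightarrow\Z/n$ becomes, after shrinking $C^{\circ}$, the reduction mod.\ $n$ of the map induced by an invertible function $C^{\circ}\rightarrow\C^*$. Thus we may assume that there is a morphism $h:C^{\circ}\rightarrow N\otimes\C^*$ with $h_*\equiv\tilde\varepsilon$ mod.\ $n$. Then $\pi\circ(g+h)_*=c$. Composing $g+h$ with $G\rightarrow J_0$, we obtain a morphism
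\[f_0:C^{\circ}\rightarrow J_0\qquad\text{such that}\qquad r\circ f_{0*}=c\,.\]

\medskip
4) \emph{Moving the curve}. Embed $C^{\circ}$ in an affine space $\A^q$, hence, using $f_0$, in $J_0\times\A^q$. Near one of its points, this smooth curve is defined by equations with independent differentials. Extend these equations to an open subset of $\mathcal{J}\times\A^q$, which is smooth over $T$. After shrinking this open subset, their zero locus $\mathcal{C}$ is smooth of relative dimension 1 over $T$, and its fiber $C_0$ is a dense open subset of $C^{\circ}$. The projection $f:\mathcal{C}\rightarrow\mathcal{J}$ coincides with $f_0$ on $C_0$.

Choose finitely many loops $\gamma^i_0$ which generate $H_1(C_0)$, and extend them to continuous families $\gamma^i_t$ over a small disk $\Delta$. The classes $\lambda^i_t:=f_{t*}\gamma^i_t\in H^3(X_t)$ form a flat section, which corresponds to $f_{0*}\gamma^i_0$ under (\ref{neron}). Hence $r(\lambda^i)=c(\gamma^i_0)$.

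For $t\neq 0$ the map $f_t:C_t\rightarrow JX_t$ extends to the smooth compactification of $C_t$, and so defines a Hodge class on each of its components. If $X_t$ is not obstructed, an odd multiple of $f_{t*}$ is therefore of the form $Z_{t*}$. By Lemma \ref{spec} there is a cycle $Z$ on $C_0\times U$ with $Z_*=mc$ and $m$ odd. Let $\bar Z$ be its closure in $C\times Y$. Since $H_1(C_0)\rightarrow H_1(C)$ is surjective and $H^3(Y)\rightarrow H^3(U)$ is injective, we have $\bar Z_*=mc$. Thus $Y$ is not obstructed, a contradiction.\qed

\medskip
We will use the Proposition as follows. Consider a smooth projective family of threefolds over an irreducible variety. If one member is obstructed, so is the very general one: join it to a very general member by a curve, and apply the Proposition with $D=\varnothing$, then Lemma \ref{inv}. Consequently, \emph{the very general member is obstructed as soon as some one-parameter family of members has an obstructed limit}.

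\section{The examples: set-up}

The Fano threefolds form 105 irreducible families. By the classical rationality constructions (see the tables in \cite[Chapter 12]{IP}, and \cite{HT}), the general member is rational or birational to a smooth cubic threefold, except for the following 13 families:

\smallskip
$\bullet$ Picard number 1, index 2: the double cover $V_2$ of $\P^3$ branched along a quartic; the sextic hypersurface $V_1\subset\P(1,1,1,2,3)$.

$\bullet$ Picard number 1, index 1: the threefolds $X_{2g-2}$ of genus $g$, for $2\leq g\leq 6$.

$\bullet$ Picard number $\geq 2$, with the numbering of \cite{MM}: the blow-ups of $V_1$ and $V_2$ along an elliptic curve (2.1 and 2.3); the double cover of $\P^1\times\P^2$ branched along a divisor of bidegree $(2,4)$ (2.2); the divisor of bidegree $(2,2)$ in $\P^2\times\P^2$ (2.6); the double covers of $\P^3$ blown up at a point, and of $(\P^1)^3$, branched along an anticanonical divisor (2.8 and 3.1).

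\smallskip
We are going to prove that the very general member of each of these families is obstructed. Relating the families through singular members is the approach of \cite{HT}; here we will derive all of them from nodal double solids.

For $0\leq k\leq 5$, let $P_k$ be the blow-up of $\P^3$ at $k$ points in general linear position. Let $L$ be the line bundle on $P_k$ defined by the quadrics through these points; it is globally generated, and $K_{P_k}=L^{-2}$. We denote by $Y_k$ a double cover of $P_k$ branched along a smooth divisor of $|L^2|$. Its anticanonical bundle is the pull-back of $L$. It is rationally connected: $Y_0$ is Fano, and for $k\geq 1$ the projection from one of the points makes $Y_k$ birational to a conic bundle over $\P^2$.

\begin{prop}\label{solids}
For $0\leq k\leq 5$, the very general $Y_k$ is obstructed.
\end{prop}

\pr Let $\Sigma\subset\P^3$ be the discriminant of a general web of quadric surfaces. It is a quartic surface with 10 nodes, which correspond to the quadrics of rank 2. Let $Y$ be obtained by blowing up the 10 nodes of the double cover of $\P^3$ branched along $\Sigma$. This is the Artin--Mumford threefold; $H^3(Y,\Z)$ contains an element of order 2 \cite{AM,B1}, so $Y$ is obstructed by Proposition \ref{tors}.

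The nodes of $\Sigma$ form a general linear section of the variety of quadrics of rank $\leq 2$, which is irreducible and nondegenerate in $\P^9$. Hence they are in general linear position \cite[Chapter III, \S 1]{ACGH}. Blow up $k$ of them. The strict transform of $\Sigma$ is a divisor of $|L^2|$ on $P_k$, with $10-k$ nodes. A pencil joining it to a smooth divisor gives a family of double covers with limit $Y$, and we conclude by Proposition \ref{main}.\qed

\medskip
Let $2\leq k\leq 5$. We recall the following classical facts (see \cite{F} for the equations of del Pezzo varieties). The linear system $|L|$ maps $P_k$ onto a projectively normal del Pezzo threefold $W_k\subset\P^{9-k}$, of degree $8-k$. It contracts the strict transforms of the lines joining two of the $k$ points, which are disjoint, and it is an isomorphism elsewhere. The variety $W_2$ is a hyperplane section of $\P^2\times\P^2$; $W_3$ is defined by the Pfaffians of a skew-symmetric $5\times5$ matrix of linear forms; $W_4$ is a complete intersection of two quadrics; $W_5$ is the Segre cubic.

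The branch divisor of a general $Y_k$ is cut out by a quadric $q$, and does not meet the contracted lines. The preimage $D$ of these lines in $Y_k$ is therefore a disjoint union of smooth rational curves, and $Y_k\smallsetminus D$ is an open subset of the double cover
\[\bar Y_k\rightarrow W_k\qquad\text{defined by}\quad y^2=q\,.\]
Thus \emph{$Y_k$ is a limit of any family of threefolds degenerating to $\bar Y_k$}.

\section{Picard number one}

\begin{prop}\label{one}
The very general threefolds $V_1$, $V_2$, and $X_{2g-2}$ for $2\leq g\leq 6$, are obstructed.
\end{prop}

\pr Since $V_2=Y_0$, this case is contained in Proposition \ref{solids}. In each of the other cases we exhibit an obstructed limit.

\medskip
\noindent$\boldsymbol{V_1}$. In coordinates $(x_0,x_1,x_2,w)$ on $\P^3$, a very general $V_2$ has an equation
\[y^2=(w^2+a)^2+bw+c\,,\]
where $a,b,c$ are very general forms in the $x_i$, of degrees $2,3,4$. Put $u=y+w^2+a$ and $z=uw$. The equation becomes $u(u-2w^2-2a)=bw+c$, so $V_2$ is birational to the sextic hypersurface
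\[2z^2+bz=u^3-2au^2-cu\]
in $\P(1,1,1,2,3)$. This hypersurface has 12 ordinary double points, at $u=z=b=c=0$. It is smooth at the other points of $u=z=0$ and at the point where all the $x_i$ vanish, and it is smooth elsewhere by Bertini's theorem. Its blow-up at the double points is obstructed by Lemma \ref{inv}, and it is a limit of a pencil of threefolds $V_1$.

\medskip
\noindent$\boldsymbol{g=2}$. The threefold $X_2$ is a double cover of $\P^3$ branched along a sextic. Let $Y$ be a very general $V_2$, with equation $y^2=f$, and let $D\subset Y$ be the del Pezzo surface $x_0=0$. Then $Y\smallsetminus D$ is isomorphic to the open subset $x_0\neq 0$ of the sextic double solid $y^2=x_0^2f$. So $Y$ is a limit of threefolds $X_2$.

\medskip
\noindent$\boldsymbol{g=3}$. We use a degeneration which appears in \cite{NO}. Let $f$ be a very general quartic form in $x_0,\ldots,x_4$, and consider the family
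\[x_0x_1=ty\,,\qquad y^2=f\]
in $\P(1,1,1,1,1,2)$. For general $t$ the fiber is the quartic $x_0^2x_1^2=t^2f$, which is smooth. For $t=0$ it is the union of two very general $V_2$, meeting along a del Pezzo surface. Each of them is a limit.

\medskip
\noindent$\boldsymbol{g=4,5,6}$. The variety $\bar Y_5$ is a complete intersection of a quadric and a cubic in $\P^5$, and $\bar Y_4$ is a complete intersection of three quadrics in $\P^6$. So they are degenerations of $X_6$ and $X_8$ respectively. The variety $\bar Y_3\subset\P^7$ is defined by a quadric and by the Pfaffians of a skew-symmetric $5\times 5$ matrix of linear forms. Since it has the expected codimension, deforming the quadric and the matrix gives a flat family. Its general member is the intersection of the Grassmannian $\G(2,5)\subset\P^9$ with a $\P^7$ and a quadric, that is, $X_{10}$. Thus $Y_5$, $Y_4$ and $Y_3$ are limits of $X_6$, $X_8$ and $X_{10}$, and Proposition \ref{solids} applies.\qed

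\section{Higher Picard number}

\begin{prop}\label{higher}
The very general members of the families $2.1$, $2.2$, $2.3$, $2.6$, $2.8$ and $3.1$ are obstructed.
\end{prop}

\pr The families 2.1 and 2.3 are birational to $V_1$ and $V_2$, and 2.8 is the family of the $Y_1$. Three cases remain.

\medskip
\noindent$\boldsymbol{2.6}$. Let $h$ be the form of bidegree $(1,1)$ which defines $W_2$. In the total space of $\O_{\P^2\times\P^2}(1,1)$, consider the family $h=ty$, $y^2=q$. Its fiber at $0$ is $\bar Y_2$, and its general fiber is the smooth divisor $h^2=t^2q$, of bidegree $(2,2)$. So $Y_2$ is a limit.

\medskip
\noindent$\boldsymbol{3.1}$. To construct $P_3$, let us blow up the points at infinity of the three coordinate axes of $\A^3\subset\P^3$. The sections of $L^2$ are then the polynomials in three variables which have degree $\leq 2$ in each variable and total degree $\leq 4$. These are also the equations of the divisors of degree $(2,2,2)$ in $(\P^1)^3$ which are singular at $(\infty,\infty,\infty)$. The general such divisor has one node and no other singularity. Therefore a very general $Y_3$ is birational to a double cover of $(\P^1)^3$ with one ordinary double point. Blowing up this point gives an obstructed limit of the family 3.1.

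\medskip
\noindent$\boldsymbol{2.2}$. Let $R$ be the blow-up of $\P^2$ at two points, with exceptional curves $E_1$ and $E_2$. It is also the blow-up of $\P^1\times\P^1$ at one point, and the pull-back of $\O(2,2)$ to $R$ corresponds to the plane quartics singular at the two points. Let $Y\rightarrow\P^1\times R$ be the pull-back of a very general double cover of type 3.1. It is smooth by Bertini's theorem, and obstructed by the previous case. The preimage $D_i$ of $\P^1\times E_i$ is a double cover of $\P^1\times\P^1$ branched along a smooth curve of bidegree $(2,2)$, hence a smooth rational surface. The complement of $D_1\cup D_2$ is an open subset of a double cover of $\P^1\times\P^2$, branched along a singular divisor of bidegree $(2,4)$. So $Y$ is a limit of the family 2.2.\qed

\section{Proof of the theorem}

The implication $\mathrm{(i)}\Rightarrow\mathrm{(ii)}$ is clear. Conversely, let $Z=\sum n_iZ_i$ be a cycle of codimension 2 on $B\times X$, with $B$ smooth and projective. The class $\xi=-\sum n_i[\O_{Z_i}]$ in $K_0(B\times X)$ has $c_1=0$ and $c_2=Z$. Every vector bundle on $B\times X$ is a quotient of a direct sum of line bundles, so we can write $\xi=[E]-[E']$, where $E$ is a vector bundle and $E'$ a direct sum of line bundles. Since $\operatorname{Pic}(X)$ is discrete, the restriction of $E'$ to $\{b\}\times X$ does not depend on $b$. Hence $E$ and $Z$ have the same Abel--Jacobi map, and $\mathrm{(ii)}\Rightarrow\mathrm{(i)}$.

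The group $H^3(X,\Z)$ of a Fano threefold is torsion free \cite{IP}. So $\mathrm{(ii)}\Rightarrow\mathrm{(iii)}$ follows from Proposition \ref{rc}. If (iv) does not hold, $X$ belongs to one of the 13 families of \S 4, and it is obstructed by Propositions \ref{one} and \ref{higher}. This gives $\mathrm{(iii)}\Rightarrow\mathrm{(iv)}$ and the last assertion of the theorem.

It remains to prove $\mathrm{(iv)}\Rightarrow\mathrm{(ii)}$. Condition (ii) is trivial for $\P^3$, and holds for a smooth cubic threefold by \cite{MT,IM,Dr}. Let us check that it is a birational invariant of threefolds. By the weak factorization theorem \cite{AKMW} it suffices to consider the blow-up $X'\rightarrow X$ of a smooth curve $\Gamma$, the case of a point being immediate. We have $JX'=JX\times J\Gamma$. If $\Phi:B\rightarrow JX$ satisfies (ii), we add to the pull-back of our cycles the sums of $m$ fibers of the exceptional divisor, with $m\geq g(\Gamma)$. The resulting map $B\times\operatorname{Sym}^m\Gamma\rightarrow JX'$ satisfies (ii). Conversely, if $\Phi':B'\rightarrow JX'$ satisfies (ii), we restrict the family to the preimage of $JX\times\{a\}$ for a general point $a$ of $J\Gamma$, and push it down to $X$.\qed

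\medskip
\noindent\textit{Proof of the Corollary} : We may replace $\mathcal{M}$ by a smooth dense open subset. A Hilbert scheme carries a universal family. A moduli space of simple bundles need not, but the projective spaces $\P(E_x)$, for a fixed $x\in X$, form a Severi--Brauer fibration $B\rightarrow\mathcal{M}$ over which a universal bundle exists. Replacing $\mathcal{M}$ by $B$ does not change the number of components of the general fiber of the Abel--Jacobi map, nor their rational connectedness \cite{GHS}. Since $X$ is obstructed, both assertions follow from Proposition \ref{rc}.\qed

\medskip
\noindent\emph{Remarks}$.-$ 1) By Lemma \ref{inv}, the very general member of each of the 13 families is not stably rational, which is the theorem of \cite{HT}. It is not stably birational to any smooth cubic threefold either. Note that the very general cubic threefold is not stably rational \cite{EGS}, so the conditions of the theorem are strictly weaker than stable rationality.

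\smallskip
2) The curve $C$ in the last assertion of the theorem can be taken to be a smooth complete intersection in $JX$, the Hodge class being given by the inclusion. Indeed, let $g:C\rightarrow JX$ be a map such that no odd multiple of $g_*$ is algebraic. We may replace $C$ by the normalization of $g(C)$. The curve $g(C)$ is a component of multiplicity one of a complete intersection of hypersurfaces of large degree. It suffices to apply Lemma \ref{spec} to a smoothing of this complete intersection, with $\mathcal{X}=X\times T$.

\smallskip
3) Proposition \ref{main} is not limited to Fano threefolds. For instance, a divisor of bidegree $(n,2)$ in $\P^2\times\P^2$ degenerates to the union of a divisor of bidegree $(n-1,2)$ and of $\P^1\times\P^2$, meeting along a smooth rational surface. Starting from the family 2.6, we see that the very general such conic bundle is obstructed for all $n\geq 2$.

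\smallskip
4) Our method says nothing about a given member of one of the 13 families. In the other direction, the family of bundles constructed above when (iv) holds need not be a component of a moduli space of stable bundles. We do not know whether it can always be chosen so, as it can for the cubic.

\end{document}
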